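\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times,hyperref}

\def\dd{{\rm d}}
\def\eps{\varepsilon}
\def\de{\partial}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\cH{\mathcal{H}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ninf}[1]{\lVert #1\rVert_{L^\infty}}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Inviscid damping in 2D elastodynamics]{Nonlinear inviscid damping in Sobolev spaces for monotone shear flows in 2D incompressible elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

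\begin{document}

\begin{abstract}
We study an inviscid, incompressible neo-Hookean material on $\TT\times\RR$ near an arbitrary uniformly monotone shear flow. We prove that perturbations that are small in $H^N$, $N\geq 8$, generate global solutions. The vertical velocity decays like $t^{-1}$, the horizontal displacement scatters to a free wave, and the solution converges uniformly to a nearby shear flow. The decay rate is attained, and the vorticity grows linearly, whenever an explicit conserved quantity is not zero. In contrast with the theory for the Euler equations, we need neither Gevrey regularity nor a spectral assumption on the profile, and the elastic modulus can be any positive number. The proof is based on a corrected energy in material coordinates, combined with a positive commutator estimate in physical coordinates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
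On the cylinder $\TT\times\RR$, an incompressible neo-Hookean material with no viscosity evolves according to
\begin{equation}\label{eq:euler}
\begin{cases}
\de_tu+u\cdot\nabla u+\nabla p=c^2\,(F_1\cdot\nabla F_1+F_2\cdot\nabla F_2),\qquad t>0,\ x\in\TT,\ y\in\RR,\\
\de_tF_j+u\cdot\nabla F_j=F_j\cdot\nabla u,\qquad j=1,2,\\
\dv u=0.
\end{cases}
\end{equation}
The unknowns are the velocity $u$, the pressure $p$ and the columns $F_1,F_2$ of the deformation gradient. The same system describes an Oldroyd-B fluid at infinite Reynolds and Weissenberg numbers. Rescaling time, we normalize the elastic modulus $c^2>0$ to be $1$. If $X(t,a)=(x,y)$ is the position of the material point $a=(a_1,a_2)\in\TT\times\RR$, then $\de_tX=u\circ X$, $\de_{a_j}X=F_j\circ X$, and \eqref{eq:euler} becomes
\begin{equation}\label{eq:lagr}
\Box X=-(\nabla p)\circ X,\qquad \det(\de X/\de a)=1,\qquad\text{where }\ \Box=\de_t^2-\de_{a_1}^2-\de_{a_2}^2 .
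\end{equation}

The \emph{shear flows} are the solutions with constant pressure given by
\begin{equation}\label{eq:shear}
\bar X=(a_1+h(t,a_2),a_2),\qquad \de_t^2h=\de_y^2h .
\end{equation}
Their velocity is $(\de_th,0)$ and their shear strain is $\theta:=\de_yh$. Let $U=\de_th|_{t=0}$ and $\theta^{in}=\theta|_{t=0}$. We call the flow \emph{uniformly monotone} if
\begin{equation}\label{hyp:mono}
U',\ \theta^{in}\text{ are bounded with all their derivatives},\qquad U'-|(\theta^{in})'|\geq\sigma>0 .
\end{equation}
For an initially undeformed material, the inequality is just $U'\geq\sigma$. The basic example is the Couette flow $h=ty$, for which $u=(y,0)$, $F_1=(1,0)$ and $F_2=(t,1)$. We address the following question.

\medskip
\begin{quote}
\textbf{Nonlinear inviscid damping}: does a small perturbation of \eqref{eq:shear} exist for all times and relax to a shear flow, although the system has no dissipation? If so, is smallness of finitely many derivatives enough?
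\end{quote}
\medskip

\noindent For the Euler equations, that is $c=0$, nonlinear inviscid damping was proved near Couette by Bedrossian and Masmoudi \cite{BM}, and near spectrally stable monotone shear flows by Ionescu and Jia \cite{IJ} and Masmoudi and Zhao \cite{MZ}; see \cite{HIZ} for vorticity that reaches a wall. The results in \cite{BM,IJ,MZ} require Gevrey regularity. Damping fails in low Sobolev spaces \cite{LZ}, echo cascades produce instabilities below Gevrey-$2$ \cite{DM}, and the Sobolev result of \cite{GL} holds on a long but finite time interval. For a conducting fluid near Couette in a parallel magnetic field, the linearized vorticity grows like $t$ and the vertical velocity decays only like $t^{-1}$. Dolce \cite{Do} propagated these bounds to the nonlinear dissipative problem, with a smallness depending on the viscosity. In the ideal case, Knobel \cite{Kn} proved stability of Gevrey perturbations of size $\eps$ up to times $\eps^{-1}$, and Li \cite{Li} obtained linear damping and scattering for slowly varying monotone shears.

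For \eqref{eq:euler}, global existence near the rest state is due to Ebin \cite{Eb} and Sideris and Thomases \cite{ST} in $\RR^3$, and to Lei \cite{Lei} in $\RR^2$; see \cite{Wa,Cai,ZZ} for a different proof and refinements. These works take place in the whole space, where waves spread in all directions. Near-affine motions of compressible materials are treated in \cite{HTWW}. Shear flows of inviscid elastic fluids have been studied through normal modes, around a steady streamwise stress \cite{AH,RH,Re,KR}. To our knowledge, nonlinear stability was not known for any uniformly monotone shear flow of \eqref{eq:euler}, including Couette.

We measure the perturbation through the displacement
\[
\xi=(f,g):=X-\bar X,\qquad \de\xi:=(\de_t\xi,\de_{a_1}\xi,\de_{a_2}\xi).
\]
Sobolev norms of $\xi$ are taken in the variable $a$, and $H^\infty=\bigcap_kH^k$. We denote by $\omega=\curl u$ the vorticity, and by $\bar\omega=-\de_t\theta(t,y)$ that of the shear flow. Both parts of the question have a positive answer.

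\begin{theorem}\label{th:main}
Assume \eqref{hyp:mono}, let $N\geq8$ be an integer and $0<\delta\leq1/2$. There exist $\eps_0,C>0$, depending only on $h,N,\delta$, with the following property. Let $X|_{t=0}$ be an area-preserving diffeomorphism of $\TT\times\RR$ and $u|_{t=0}$ a divergence-free field, such that $g(0),\de\xi(0)\in H^\infty$ and
\[
\eps:=\norm{\de\xi(0)}_{H^N}\leq\eps_0 .
\]
Then \eqref{eq:lagr} has a unique global solution with $g,\de\xi\in C^\infty([0,\infty);H^\infty)$, and the following holds.
\begin{enumerate}
\item[(i)] \emph{(Stability.)} For all $t\geq0$,
\begin{equation}\label{bd:stab}
\norm{\de\xi(t)}_{H^{N-2}}\leq C\eps,\qquad \norm{\de\xi(t)}_{H^{N}}\leq C\eps(1+t)^\delta .
\end{equation}
\item[(ii)] \emph{(Inviscid damping.)} The vertical components satisfy
\begin{equation}\label{bd:damp}
\norm{(g,\de g)(t)}_{H^{N-3}}+\norm{(u^2,F_1^2,F_2^2-1)(t)}_{L^2\cap L^\infty}\leq \frac{C\eps}{1+t}.
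\end{equation}
\item[(iii)] \emph{(Scattering.)} There is a solution of $\Box f_\infty=0$ such that
\begin{equation}\label{bd:scat}
\norm{\de(f-f_\infty)(t)}_{H^{N-2}}\leq C\eps(1+t)^{-1+\delta}.
\end{equation}
If $(u_\infty,F_\infty)$ is the shear flow associated to $h_\infty=h+\frac1{2\pi}\int_\TT f_\infty\,\dd a_1$, then
\begin{equation}\label{bd:conv}
\lim_{t\to\infty}\ninf{(u,F)(t)-(u_\infty,F_\infty)(t)}=0 .
\end{equation}
\item[(iv)] \emph{(Sharpness.)} The quantity $\cK=\int\de_t\xi\cdot\de_{a_1}\xi\,\dd a$ is conserved. If $\cK\neq0$, then for all large $t$
\begin{equation}\label{bd:sharp}
\norm{u^2(t)}_{L^2}\geq\frac{|\cK|}{C\eps\, t},\qquad \frac{|\cK|}{C\eps}\,t\leq\norm{(\omega-\bar\omega)(t)}_{L^2}\leq C\eps t .
\end{equation}
\end{enumerate}
\end{theorem}

For instance, one can take an undeformed material with initial velocity $(U(y),0)+v$, where $\dv v=0$. In that case $\eps=\norm{v}_{H^N}$. Smoothness of the data is only a qualitative assumption, since no norm beyond $H^N$ enters the constants. The bound \eqref{bd:damp} says that the material lines $\{a_2=\text{const}\}$ straighten. Along these lines, the particles keep oscillating as a free wave. Since the material is sheared by an amount of order $t$, such oscillations create small scales in physical space, which explains the growth in \eqref{bd:sharp}. Dispersion of the free wave is used only to deduce \eqref{bd:conv} from \eqref{bd:scat}.

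\subsection*{Proof strategy}
In material coordinates, the constraint in \eqref{eq:lagr} forces $g$ to be smaller than $f$ by a factor $t$, at the cost of one derivative. Paying more regularity, we find that the force in the equation for $f$ is $O(t^{-2})$. Hence low norms stay bounded provided that a high norm grows slowly. Schemes with two energy levels of this type appear in \cite{Lei} and, near Couette, in \cite{BBCZD,Do}. The real issue is the high norm, because the velocity gradient is of size $\eps t$ and the standard estimate only gives a bound $\exp(C\eps t^2)$. We proceed in two steps.
\begin{enumerate}
\item We modify the material derivatives $\de^\alpha$ by terms of the same order with coefficients $\de g=O(\eps/t)$. The new operators $\cD^\alpha$, defined in \eqref{def:D}, respect the gradient structure of the force and the constraint up to errors $O(1/t)$. They are in the spirit of Alinhac's good unknown \cite{Al}. Since the coefficients are scalar, the additional terms in the energy identity are time derivatives of small cross terms, up to admissible errors. Cross terms are used to correct the energy near Couette in \cite{ADM,Do}, and for quasilinear equations in \cite{HITW}.
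\item The remaining growth rate is $C/t$ with $C$ large. It multiplies the top-order norm of the pressure, which we show to be governed by bounded \emph{physical} frequencies. Monotonicity makes both families of elastic waves drift across these frequencies, so this norm is small on average in time. We prove this with a positive commutator, as in the conjugate operator method used for linear damping in \cite{GNRS}; related weights appear in \cite{Li}.
\end{enumerate}

\begin{remark}
The profile $U$ may have inflection points and may be unstable for the Euler equations. Such an instability can only act during an initial transient, because the tension along the streamlines grows without bound. The transient affects the size of $\eps_0$, and we claim no uniformity as $c\to0$. We do not know whether the factor $(1+t)^\delta$ in \eqref{bd:stab} can be removed.
\end{remark}

\begin{remark}
The condition $\cK\neq0$ is open. If $\de_{a_1}\xi(0)\neq0$, it can be achieved by an arbitrarily small change of the data. Indeed, the field $\de_{a_1}\xi(0)$ is divergence free, and adding $\lambda\de_{a_1}\xi(0)$ to the initial velocity changes $\cK$ by $\lambda\norm{\de_{a_1}\xi(0)}^2_{L^2}$.
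\end{remark}

\subsection{Notation}
We identify functions of $a$ and of $(x,y)$ through $X$. The material derivatives are $\de_0=\de_t|_a$ and $\de_j=\de_{a_j}$, and we set $\de=(\de_0,\de_1,\de_2)$, $D=(\de_1,\de_2)$. The index $\mu$ ranges over $\{0,1,2\}$ and $j$ over $\{1,2\}$. We write $\de^\alpha$ for material derivatives, where multi-indices are spatial unless we call them space-time, and $e_\mu$ for the unit multi-indices. The operators $\nabla=(\de_x,\de_y)$, $\dv$, $\curl$, $\Delta$ always act in the physical variables. Components of vectors carry superscripts.

Since $X$ preserves area, the $L^2$ norm $\norm{\cdot}$ and scalar product $\ip{\cdot,\cdot}$ are the same in both coordinates. Material Sobolev norms are
\[
\norm{\phi}_k^2=\norm{\phi}^2+\sum_{|\alpha|=k}\norm{\de^\alpha\phi}^2,
\]
while $\cH^s$ is the Sobolev space in $(x,y)$. We denote by $\phi_=$ the average in $a_1$, by $\phi_{\neq}=\phi-\phi_=$ the remainder, and by $[\phi]$ the average in $x$ at fixed $y$.

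In Sections \ref{sec:boot} and \ref{sec:proof}, constants in $\lesssim$ depend only on $h$ and $N$. A function is $O(A)$, or $O_\infty(A)$, if its norm in $L^2$, or in $L^\infty$, is $\lesssim A$. We often use the Gagliardo--Nirenberg--Moser inequality
\begin{equation}\label{bd:prod}
\norm{\de^\beta\phi\,\de^\gamma\psi}\lesssim\ninf{\phi}\norm{\psi}_k+\norm{\phi}_k\ninf{\psi},\qquad|\beta|+|\gamma|\leq k,
\end{equation}
and we specify the triple $(\phi,\psi,k)$ when the choice matters.

\section{Linearized problem}
We describe the mechanism in the case $h=ty$; the nonlinear proof is independent of this section. Let $(k,\ell)$, $k\neq0$, be the frequency dual to $a$, and set $s=t-\ell/k$. The physical frequency is $k(1,-s)$, and the linearization of \eqref{eq:lagr} is
\[
\de_t^2\hat\xi+(k^2+\ell^2)\hat\xi=-ik(1,-s)\hat p,\qquad(1,-s)\cdot\hat\xi=0 .
\]
Thus $\hat\xi=z\,n$ with $n=(s,1)/\sqrt{1+s^2}$. The amplitude $z$ plays the role of the symmetric variables of \cite{ADM,Do}.

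\begin{proposition}
The energy $\mathcal E=|\de_tz|^2+(k^2+\ell^2)|z|^2$ of a nonzero solution satisfies
\[
\Big|\log\frac{\mathcal E(t)}{\mathcal E(0)}\Big|\leq\frac{\pi}{2\sqrt{k^2+\ell^2}} .
\]
\end{proposition}
\begin{proof}
We have $n\cdot\de_tn=0$ and $n\cdot\de_t^2n=-|\de_tn|^2=-(1+s^2)^{-2}$. The scalar product of the equation with $n$ gives $\de_t^2z+(k^2+\ell^2)z=(1+s^2)^{-2}z$. Hence $|\de_t\mathcal E|\leq(k^2+\ell^2)^{-1/2}(1+s^2)^{-2}\mathcal E$, and we integrate in time.
\end{proof}

Since $|\hat g|=|z|/\sqrt{1+s^2}$, one derivative buys a factor $t^{-1}$ on $g$. Moreover, the energy changes mostly near the critical time $t=\ell/k$, at a rate $O(1/t)$ and during a time $O(1)$. The two steps described in the introduction are nonlinear versions of these last two facts.

\section{Nonlinear problem}
Let $\{\phi,\psi\}=\de_1\phi\,\de_2\psi-\de_2\phi\,\de_1\psi$. We have $x=a_1+h(t,a_2)+f$ and $y=a_2+g$, and the constraint is $\{x,y\}=1$. Unless stated otherwise, $\theta$ is evaluated at $(t,a_2)$. By the chain rule,
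\begin{gather}
\de_x\phi=\{\phi,y\}=\de_1\phi+\{\phi,g\},\qquad \de_y\phi=\{x,\phi\}=\de_2\phi-\theta\de_1\phi+\{f,\phi\},\label{eq:dxdy}\\
\{\phi,\psi\}=\de_x(\phi\,\de_y\psi)-\de_y(\phi\,\de_x\psi).\label{eq:brdiv}
\end{gather}
For a space-time multi-index $\gamma\neq0$, we also have
\begin{equation}\label{eq:brx}
\{\de^\gamma x,\phi\}=-\de^\gamma\theta\,\de_1\phi+\{\de^\gamma f,\phi\},\qquad\{\phi,\de^\gamma y\}=\{\phi,\de^\gamma g\}.
\end{equation}
The constraint can be written as
\begin{equation}\label{eq:constr}
\theta\,\de_1g=\de_1f+\de_2g+\{f,g\}.
\end{equation}
Its average in $a_1$ is $\de_2(g+g\de_1f)_==0$. Since $g\in L^2$, this gives
\begin{equation}\label{eq:gzero}
g_==-(g_{\neq}\de_1f)_= .
\end{equation}
Differentiating $\{x,y\}=1$ once, we get
\begin{equation}\label{eq:divX}
\dv\de_\mu X=0,\qquad\text{and therefore}\qquad\de_j\phi=\dv(\phi\,\de_jX).
\end{equation}
Applying $\Box$ instead, we find that the force $G:=-\nabla p=\Box\xi$ solves
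\begin{equation}\label{eq:G}
\dv G=-S,\quad\curl G=0,\qquad S:=2\sum_\mu s_\mu\{\de_\mu x,\de_\mu g\}=2\sum_\mu s_\mu\big(\{\de_\mu f,\de_\mu g\}-\de_\mu\theta\,\de_1\de_\mu g\big),
\end{equation}
where $s_0=1$ and $s_1=s_2=-1$. Finally, d'Alembert's formula gives $(\de_0\pm\de_2)\theta=(U'\pm(\theta^{in})')(a_2\pm t)$. By \eqref{hyp:mono}, all derivatives of $\theta$ of positive order are bounded, and
\begin{equation}\label{bd:theta}
\de_0\theta-|\de_2\theta|\geq\sigma,\qquad\sigma t-\ninf{\theta^{in}}\leq\theta\lesssim1+t .
\end{equation}

To compare with the Eulerian unknowns, let $V_0=u$ and $V_j=F_j$, so that $V_\mu=\de_\mu X$. Let $\bar V_0=(\de_th(t,y),0)$, $\bar V_1=(1,0)$, $\bar V_2=(\theta(t,y),1)$. The fields $v_\mu=V_\mu-\bar V_\mu$ are divergence free and
\begin{equation}\label{eq:v}
v_\mu=\de_\mu\xi+\big((\de_\mu h)(t,a_2)-(\de_\mu h)(t,a_2+g),\,0\big).
\end{equation}

\begin{lemma}[Local theory]\label{lem:local}
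Data as in Theorem \ref{th:main} generate a unique maximal solution, with $g,\de\xi$ smooth in time with values in $H^\infty$. It continues as long as $\norm{\de\xi}_N$ stays bounded. For every $T$, if $\eps$ is small enough depending on $T$, the solution exists on $[0,T]$ and $\norm{\de\xi}_N\leq C_T\eps$ there.
\end{lemma}
\begin{proof}
In the physical variables, \eqref{eq:euler} reads
\begin{align*}
&\de_tv_0+V_0\cdot\nabla v_0-\sum_jV_j\cdot\nabla v_j+\nabla p=-v_0\cdot\nabla\bar V_0+\sum_jv_j\cdot\nabla\bar V_j,\\
&\de_tv_j+V_0\cdot\nabla v_j-V_j\cdot\nabla v_0=-v_0\cdot\nabla\bar V_j+v_j\cdot\nabla\bar V_0 .
\end{align*}
This system is symmetric hyperbolic up to the pressure, and $\nabla\bar V_\mu$ is bounded with all its derivatives. The classical energy method (see \cite[Chapter 3]{MB}) gives local existence, uniqueness and
\[
\frac{\dd}{\dd t}\norm{v}_{\cH^k}\leq C_k(1+\ninf{\nabla v})\norm{v}_{\cH^k},\qquad k\geq3 .
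\]
This proves the statement with $\norm{v}_{\cH^N}$ in place of $\norm{\de\xi}_N$. We recover $X$ from $\de_tX=u\circ X$, and the identity $\de_jX=F_j\circ X$ propagates from $t=0$. By \eqref{eq:gzero}, $\norm{g}\leq(1+\ninf{\de_1f})\norm{\de_1g}$, and $\de_\mu g=v_\mu^2$. Hence \eqref{eq:v}, \eqref{eq:dxdy}, the formula $\de_j=V_j\cdot\nabla$ and \eqref{bd:prod} show that, on bounded time intervals, each of $\norm{v}_{\cH^k}$ and $\norm{\de\xi}_k$ controls the other, linearly when it is small.
\end{proof}

\subsection{Energy functionals and the bootstrap scheme}\label{sec:boot}
The quantities to control are
\[
E_m:=\norm{\de\xi}_m=\Big(\sum_\mu\norm{\de_\mu\xi}_m^2\Big)^{1/2},\qquad E:=E_N,\qquad P:=\norm{Dp}_{N-1}.
\]
Observe that $P$ is finite, since $\de_jp=-\de_jX\cdot G$. In view of Lemma \ref{lem:local}, only large times matter. We use a single parameter $\eta>0$ to measure both the size of the solution and the inverse of the initial time.

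\medskip
\begin{quote}
\textbf{Bootstrap hypothesis:} with $T_0:=1/\eta$, the solution exists on $[T_0,T_\star]$ and satisfies there
\begin{equation}\label{H}\tag{H}
E_6(t)\leq\eta .
\end{equation}
\end{quote}
\medskip

\noindent We always take $\eta$ small in terms of $h$ and $N$, and we use $1/t\leq\eta$ without further comment. The next two lemmas, proved in Section \ref{sec:proof}, hold on $[T_0,T_\star]$ under \eqref{H}. The first one trades regularity for decay.

\begin{lemma}\label{lem:decay}
For $6\leq m\leq N$,
\begin{gather}
\norm{g}_m+\norm{\de g}_{m-1}+\norm{\de_1\de g}_{m-1}\lesssim E_m/t,\label{bd:g}\\
\norm{G^1}_{N-2}\lesssim E/t^2.\label{bd:G1}
\end{gather}
\end{lemma}

The second one contains the top-order inequalities.

\begin{lemma}\label{lem:energy}
There is a $C^1$ function $R(t)$ such that
\begin{equation}\label{bd:energy}
|R|\lesssim\eta E^2,\qquad\frac{\dd}{\dd t}(E^2+R)\lesssim\frac{EP+\eta E^2}{t}.
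\end{equation}
For every $K\geq1$ there is a $C^1$ function $M(t)$ such that
\begin{equation}\label{bd:mor}
|M|\leq C_KE^2,\qquad P^2+\frac{\dd M}{\dd t}\leq\Big(\frac CK+C_K\eta\Big)E^2,
\end{equation}
where $C$ depends only on $h,N$, and $C_K$ only on $h,N,K$.
\end{lemma}

Together they yield the following.

\begin{proposition}[Bootstrap improvement]\label{prop:boot}
There exists $\eta=\eta(h,N,\delta)>0$ such that \eqref{H} implies
\begin{equation}\label{bd:boot}
E(t)\leq2E(T_0)(t/T_0)^\delta,\qquad E_{N-2}(t)\lesssim E(T_0),\qquad T_0\leq t\leq T_\star .
\end{equation}
\end{proposition}

\subsection{Proof of the main theorem}
Fix $\eta$ as in Proposition \ref{prop:boot}. In this subsection, constants may also depend on $\delta$. By Lemma \ref{lem:local}, $E\lesssim\eps$ on $[0,T_0]$. Since $N-2\geq6$, for $\eps_0$ small \eqref{bd:boot} improves \eqref{H} to $E_6\leq\eta/2$, and it keeps $E$ bounded on bounded intervals. By continuity, the solution is global and \eqref{bd:stab} holds. The bound \eqref{bd:damp} follows from \eqref{bd:g} with $m=N-2$, because $(u^2,F_1^2,F_2^2-1)=\de g$.

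By \eqref{bd:G1}, $\norm{\Box f}_{N-2}\lesssim\eps(1+t)^{-2+\delta}$. Duhamel's formula for the wave group, which preserves $\norm{\de\,\cdot\,}_{N-2}$, gives \eqref{bd:scat}. Each nonzero Fourier mode in $a_1$ of $f_\infty$ solves a one-dimensional Klein--Gordon equation. Hence $\ninf{\de(f_\infty)_{\neq}}\to0$: this is the usual dispersive decay for finitely many modes with Schwartz data, and it extends by density and Sobolev embedding. Moreover,
\[
(\de_\mu h_\infty)(t,y)-(\de_\mu h_\infty)(t,a_2)=O_\infty(\ninf{g}).
\]
Together with \eqref{bd:damp} and \eqref{bd:scat}, these two facts give \eqref{bd:conv}.

Integrating by parts, $\dd\cK/\dd t=\ip{G,\de_1\xi}$. This vanishes because $G$ is a gradient and $\de_1\xi=\de_1X-(1,0)$ is divergence free. Next,
\[
|\cK|\leq\norm{\de_0\xi_{\neq}}\norm{\de_1\xi}\lesssim\eps\big(\norm{\de_0f_{\neq}}+\eps/t\big),
\]
so that $\norm{\de_1\de_0f}\geq\norm{\de_0f_{\neq}}\gtrsim|\cK|/\eps$ for large $t$. The time derivative of \eqref{eq:constr} and \eqref{bd:damp} show that $\de_1(\theta\de_0g-\de_0f)=O(\eps/t)$, whence $\theta\de_0g_{\neq}=\de_0f_{\neq}+O(\eps/t)$. By \eqref{eq:dxdy} we also have
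\[
\omega-\bar\omega=\de_x\de_0g-\de_y\de_0x+(\de_0\theta)(t,y)=\theta\,\de_1\de_0f+O(\eps).
\]
Since $\theta$ is comparable to $t$, \eqref{bd:sharp} follows. \qed

\section{Proof of the bootstrap proposition}\label{sec:proof}
We first deduce the proposition from the two lemmas, whose proofs occupy the rest of the section.

\begin{proof}[Proof of Proposition \ref{prop:boot}]
By \eqref{bd:energy} and Young's inequality, there is $L=L(h,N,\delta)$ such that
\[
\frac{\dd}{\dd t}(E^2+R)\leq\frac1t\Big(\big(\tfrac\delta2+C\eta\big)E^2+LP^2\Big).
\]
Define $\mathsf E=E^2+R+LM/t$. From \eqref{bd:mor} and $|M|/t\leq C_K\eta E^2$ we obtain
\[
|\mathsf E-E^2|\leq(C+LC_K)\eta E^2,\qquad
\frac{\dd\mathsf E}{\dd t}\leq\frac1t\Big(\frac\delta2+C\eta+\frac{LC}K+2LC_K\eta\Big)E^2 .
\]
We choose first $K$ large and then $\eta$ small, so that $|\mathsf E-E^2|\leq E^2/2$ and $\dd\mathsf E/\dd t\leq\delta E^2/t\leq2\delta\mathsf E/t$. This gives the first bound in \eqref{bd:boot}. For the second one, \eqref{bd:g} implies $\norm{\de g}_{N-2}\lesssim E/t\lesssim E(T_0)$. The energy estimate for $\Box f=G^1$ and \eqref{bd:G1} imply
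\[
\norm{\de f(t)}_{N-2}\lesssim E(T_0)+\int_{T_0}^t\frac{E(\tau)}{\tau^2}\,\dd\tau\lesssim E(T_0).\qedhere
\]
\end{proof}

\subsection{Toolbox}
From now on \eqref{H} is in force. Sobolev embedding gives $\norm{\de\xi}_{W^{4,\infty}}\lesssim\eta$ in the material variables. By \eqref{bd:theta}, $1/\theta$ and all its derivatives are $O_\infty(1/t)$. Since $\de_1=\de_1X\cdot\nabla$, and by \eqref{eq:dxdy}, we have the pointwise bounds
\begin{equation}\label{bd:d1}
|\de_1\phi|\lesssim|\nabla\phi|,\qquad|\de_x\phi|\lesssim|D\phi| .
\end{equation}

\begin{proof}[Proof of \eqref{bd:g}]
Let $r$ be the right-hand side of \eqref{eq:constr}. Applying \eqref{bd:prod} with $(\de\xi,\de\xi,m)$, we get $\norm{r}_m+\norm{\de_0r}_{m-1}\lesssim E_m$. The identities $\theta\de_1g=r$ and $\theta\de_1\de_0g=\de_0r-\de_0\theta\,\de_1g$ then give
\[
\norm{\de_1g}_m+\norm{\de_1\de_0g}_{m-1}\lesssim E_m/t .
\]
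By Poincar\'e's inequality in $a_1$, this proves \eqref{bd:g} for $g_{\neq}$. In particular $g_{\neq},\de_0g_{\neq}=O_\infty(\eta/t)$. It follows from \eqref{eq:gzero}, its time derivative and \eqref{bd:prod} that $\norm{g_=}_m+\norm{\de_0g_=}_{m-1}\lesssim\eta E_m/t$.
\end{proof}

Taking $m=6$, we record that
\begin{equation}\label{bd:glow}
\ninf{g}+\norm{\de g}_{W^{3,\infty}}\lesssim\eta/t .
\end{equation}
Thus $\de_x\de_\mu g=O_\infty(\eta/t)$, while \eqref{eq:divX} gives $\de_y\de_\mu g=-\de_x\de_\mu x=-\de_1\de_\mu f-\{\de_\mu x,g\}$. Therefore
\begin{equation}\label{eq:gradg}
\nabla\de_\mu g=(0,-\de_1\de_\mu f)+O_\infty(\eta/t).
\end{equation}
This identity is responsible for the cancellations at top order. The next lemma will be applied to the pressure and to the force.

\begin{lemma}\label{lem:mix}
Let $D\phi\in H^\infty$ and $0\leq k\leq N$. Then
\begin{align}
t\norm{\de_1\phi}_k&\lesssim\norm{D\phi}_k+\norm{\de_y\phi}_k+E\ninf{D\phi},\label{bd:mixa}\\
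\norm{D\phi}_k&\lesssim\norm{\de_1D\phi}_k+\norm{\de_y\phi}_k+E\ninf{D\phi}.\label{bd:mixb}
\end{align}
If $k\leq4$, the last term can be omitted in both inequalities.
\end{lemma}
\begin{proof}
We have $\norm{\{f,\phi\}}_k\lesssim\eta\norm{D\phi}_k+E\ninf{D\phi}$, and the last term is not needed when $k\leq4$. By \eqref{eq:dxdy},
\[
\theta\de_1\phi=\de_2\phi-\de_y\phi+\{f,\phi\}.
\]
Dividing by $\theta$ gives \eqref{bd:mixa}. Averaging in $a_1$ gives $(\de_2\phi)_==(\de_y\phi-\{f,\phi\})_=$. We bound $(D\phi)_{\neq}$ by Poincar\'e's inequality and absorb $\eta\norm{D\phi}_k$ to get \eqref{bd:mixb}.
\end{proof}

\subsection{Bounds on the force below top order}
The elliptic system \eqref{eq:G} gains one physical derivative, so we consider $A_k:=\sum_{|\beta|\leq k}\norm{\de^\beta G}_{\cH^1}$. By \eqref{bd:d1}, $\norm{G}_k+\norm{\de_1G}_k\lesssim A_k$.

\begin{lemma}\label{lem:force}
We have
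\begin{gather}
A_{N-2}\lesssim E/t,\qquad A_{N-1}\lesssim\eta E,\qquad\ninf{(G,DG,Dp)}\lesssim\eta/t,\label{bd:A}\\
\norm{\de_1p}_{N-1}\lesssim(P+\eta E)/t,\qquad\norm{Dp}_{N-2}\lesssim(P+E)/t.\label{bd:p}
\end{gather}
\end{lemma}
\begin{proof}
Let $6\leq m\leq N$. We use \eqref{bd:g}, \eqref{bd:glow}, and \eqref{bd:prod} with $(D\de f,D\de g,k)$ for $k=m-2,m-1$, to get
\begin{equation}\label{bd:S}
\norm{S}_{m-2}\lesssim E_m/t,\qquad\norm{S}_{m-1}\lesssim\eta E_m .
\end{equation}
Recall that $\norm{\nabla W}^2=\norm{\dv W}^2+\norm{\curl W}^2$ for $W\in\cH^1$. Thus $\norm{G-[G]}\leq\norm{\nabla G}=\norm{S}$. Clearly $[G^1]=0$. By \eqref{eq:brdiv}, $[S]=2\de_y\sum_\mu s_\mu[\de_\mu g\,\de_x\de_\mu x]$. Since $\de_y[G^2]=-[S]$ and $G,\de g\in L^2$, we infer
\[
[G^2]=-2\sum_\mu s_\mu[\de_\mu g\,\de_x\de_\mu x]=O(\norm{\de g}).
\]
Hence $A_0\lesssim E_6/t$.

Let $1\leq|\beta|=k\leq N-1$. We apply $\de^\beta$ to the equations
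\[
\{G^1,y\}+\{x,G^2\}=-S,\qquad\{G^2,y\}-\{x,G^1\}=0 .
\]
By \eqref{eq:brx}, both $\dv\de^\beta G+\de^\beta S$ and $\curl\de^\beta G$ are linear combinations of components of
\begin{equation}\label{eq:comG}
\de^\gamma\theta\,\de_1\de^{\beta-\gamma}G,\qquad\{\de^\gamma\xi,\de^{\beta-\gamma}G\},\qquad0\neq\gamma\leq\beta .
\end{equation}
Terms of the first type are $O(A_{k-1})$. Those of the second type are $O(\eta A_k)$ if $k\leq4$. In general they are $O(\eta A_k+E\ninf{DG})$, by \eqref{bd:prod} with $(D^2\xi,DG,k-1)$. This bounds $\norm{\nabla\de^\beta G}$. Next, \eqref{bd:mixb} in $L^2$, applied to the derivatives of $G$ of order $k-1$, gives
\[
\sum_{|\beta|=k}\norm{\de^\beta G}\lesssim\sum_{|\beta|=k}\norm{\nabla\de^\beta G}+A_{k-1}.
\]
After absorbing $\eta A_k$, we arrive at
\[
A_k\lesssim\norm{S}_k+A_{k-1}+\mathbf 1_{\{k>4\}}E\ninf{DG}.
\]
Induction up to $k=4$ and \eqref{bd:S} give $A_4\lesssim E_6/t$, so that $G,DG=O_\infty(\eta/t)$. Continuing the induction, we obtain the bounds on $A_{N-2}$ and $A_{N-1}$.

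Since $\de_1p=-\de_1X\cdot G$, we have $\norm{\de_1p}_4\lesssim\eta/t$. Then \eqref{bd:mixb} with $k=3$ and $\de_yp=-G^2$ give $\ninf{Dp}\lesssim\norm{Dp}_3\lesssim\eta/t$. Finally, the first bound in \eqref{bd:p} is \eqref{bd:mixa} with $k=N-1$, and the second one follows from it and \eqref{bd:mixb} with $k=N-2$.
\end{proof}

\subsection{The corrected derivatives}
For a space-time multi-index $\beta$, let $\beta(\mu)=\beta-e_\mu+e_2$ and
\begin{equation}\label{def:D}
\cD^\beta:=\de^\beta-\sum_\mu\beta_\mu\,(\de_\mu g)\,\de^{\beta(\mu)},
\end{equation}
where terms with $\beta_\mu=0$ are absent. Notice that $|\beta(\mu)|=|\beta|$, and that $\beta(\mu)$ has no more time derivatives than $\beta$.

\begin{lemma}\label{lem:comm}
Let $\alpha$ be spatial with $|\alpha|=N$. Let $\beta$ be a space-time multi-index with $|\beta|=N+1$ and $\beta_0\leq1$. Then
\begin{align}
\de^\alpha G+\nabla\de^\alpha p&=O\big(\eta(P+E)\big),&\dv\de^\beta\xi&=O(\eta E),\label{bd:crude}\\
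\cD^\alpha G+\nabla\cD^\alpha p&=O\big((P+\eta E)/t\big),&\dv\cD^\beta\xi&=O(E/t).\label{bd:fine}
\end{align}
\end{lemma}
\begin{proof}
$\bullet$ \textit{The gradient.} Set $Q=(P+\eta E)/t$. We expand $-\de^\alpha G^1=\de^\alpha\{p,y\}$. Apart from $\de_x\de^\alpha p$, we get the terms $\{\de^{\alpha-\gamma}p,\de^\gamma g\}$ with $\gamma\neq0$. They are $O(\eta(E+P)/t)=O(Q)$, by \eqref{bd:prod} with $(Dp,D^2g,N-1)$.

In $-\de^\alpha G^2=\de^\alpha\{x,p\}$, apart from $\de_y\de^\alpha p$, \eqref{eq:brx} produces three kinds of terms.
\begin{itemize}
\item[--] The terms $\de^\gamma\theta\,\de_1\de^{\alpha-\gamma}p$ with $\gamma\neq0$ are $O(Q)$ by \eqref{bd:p}.
\item[--] The terms $\{\de^\gamma f,\de^{\alpha-\gamma}p\}$ with $|\gamma|\geq2$ are $O(\eta\norm{Dp}_{N-2}+E\ninf{Dp})=O(Q)$, by \eqref{bd:prod} with $(D^3f,Dp,N-2)$.
\item[--] For $\gamma=e_j$, \eqref{bd:p} gives $\alpha_j\{\de_jf,\de^{\alpha-e_j}p\}=\alpha_j\de_1\de_jf\,\de^{\alpha(j)}p+O(Q)$.
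\end{itemize}
Using \eqref{eq:gradg}, we can combine the two components as
\[
\de^\alpha G=-\nabla\de^\alpha p+\sum_j\alpha_j(\nabla\de_jg)\,\de^{\alpha(j)}p+O(Q).
\]
This proves the first bound in \eqref{bd:crude}. It also shows that
\[
\cD^\alpha G+\nabla\cD^\alpha p=-\sum_j\alpha_j\,\de_jg\,\big(\de^{\alpha(j)}G+\nabla\de^{\alpha(j)}p\big)+O(Q),
\]
and the sum is $O(Q)$ by \eqref{bd:glow} and the bound just proved.

\medskip
$\bullet$ \textit{The divergence.} We apply $\de^\beta$ to $\{x,y\}=1$. Apart from $\dv\de^\beta\xi=\{\de^\beta f,y\}+\{x,\de^\beta g\}$, there are again three kinds of terms.
\begin{itemize}
\item[--] The terms $\de^\gamma\theta\,\de_1\de^{\beta-\gamma}g$ with $\gamma\neq0$ are $O(E/t)$ by \eqref{bd:g}.
\item[--] The terms $\{\de^\gamma f,\de^{\beta-\gamma}g\}$ with $2\leq|\gamma|\leq N$ are $O(\eta E/t)$. This follows from \eqref{bd:prod} with $(D^2\de f,D\de g,N-2)$, \eqref{bd:g} and \eqref{bd:glow}.
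\item[--] For $\gamma=e_\mu$, \eqref{bd:g} gives $\beta_\mu\{\de_\mu f,\de^{\beta-e_\mu}g\}=\beta_\mu\de_1\de_\mu f\,\de^{\beta(\mu)}g+O(E/t)$.
\end{itemize}
Hence, by \eqref{eq:gradg},
\[
\dv\de^\beta\xi=\sum_\mu\beta_\mu(\nabla\de_\mu g)\cdot\de^{\beta(\mu)}\xi+O(E/t).
\]
This is $O(\eta E)$, and consequently
\[
\dv\cD^\beta\xi=-\sum_\mu\beta_\mu\,\de_\mu g\,\dv\de^{\beta(\mu)}\xi+O(E/t)=O(E/t).\qedhere
\]
\end{proof}

\subsection{Bounds on the pressure at top order}
We now show that, up to a small error, $P$ is controlled by a negative norm in the physical variables.

\begin{lemma}\label{lem:P}
Let $\rho^2:=\sum_{|\alpha|=N}\sum_\mu\norm{\de_\mu\de^\alpha g}^2_{\cH^{-1}}$. Then $P\lesssim\rho+\eta E$. In particular, $P\lesssim E$.
\end{lemma}
\begin{proof}
By \eqref{eq:divX}, $[\de_j\phi]=\de_y[\phi\,\de_jy]$. Since $\de_jy$ is bounded,
\begin{equation}\label{bd:zero}
\norm{[\de_j\phi]}_{\cH^{-1}}\lesssim\norm{\phi}.
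\end{equation}
Fix $|\alpha|=N$ and let $q=\de^\alpha p$. Every physical frequency of modulus less than $1$ belongs to the $x$-average, so $\norm{q}\lesssim\norm{\Delta q}_{\cH^{-2}}+\norm{[q]}_{\cH^{-1}}$. By \eqref{bd:crude}, \eqref{bd:zero} and \eqref{bd:p}, this gives
\begin{equation}\label{bd:q}
\norm{q}\lesssim\norm{\dv\de^\alpha G}_{\cH^{-2}}+\eta(P+E).
\end{equation}
The function $\dv\de^\alpha G+\de^\alpha S$ is a combination of the terms \eqref{eq:comG} with $\beta=\alpha$. Those involving $\theta$ are $O(A_{N-1})=O(\eta E)$. The brackets with $|\gamma|\geq2$ are $O(\eta E)$, by \eqref{bd:prod} with $(D^3\xi,DG,N-2)$. For $|\gamma|=1$, \eqref{eq:brdiv} gives
\[
\norm{\{\de^\gamma\xi,\de^{\alpha-\gamma}G\}}_{\cH^{-1}}\lesssim\ninf{D\xi}A_{N-1}\lesssim\eta E .
\]

It remains to bound $\de^\alpha S$ in $\cH^{-2}$. Set $\zeta_\mu=\de_\mu\de^\alpha\xi$. By \eqref{bd:g}, and by \eqref{bd:prod} with $(D^2\de f,D^2\de g,N-2)$,
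\[
\de^\alpha S=2\sum_\mu s_\mu\Big(\{\zeta_\mu^1,\de_\mu g\}+\{\de_\mu f,\zeta^2_\mu\}-\de_\mu\theta\,\de_1\zeta^2_\mu\Big)+O(\eta E).
\]
The first bracket has $\cH^{-1}$ norm $\lesssim\eta E$, by \eqref{eq:brdiv} and \eqref{eq:gradg}. For the second one, let $w=\de_\mu f$ and write
\[
\{w,\zeta_\mu^2\}=\de_x(w\dv\zeta_\mu)-\dv(w\,\de_x\zeta_\mu),\qquad w\,\de_x\zeta_\mu=\de_x(w\zeta_\mu)-\zeta_\mu\de_xw .
\]
The large derivative $\de_yw$ does not appear. Since $w,\de_xw=O_\infty(\eta)$ and $\dv\zeta_\mu=O(\eta E)$, this bracket has $\cH^{-2}$ norm $\lesssim\eta E$. For the last term, \eqref{eq:divX} gives
\[
\de_\mu\theta\,\de_1\zeta_\mu^2=\de_1(\zeta_\mu^2\de_\mu\theta)=\de_x(\zeta_\mu^2\de_\mu\theta)+\dv(\zeta_\mu^2\de_\mu\theta\,\de_1\xi).
\]
As $\de_\mu\theta$ does not depend on $a_1$, \eqref{eq:dxdy} shows that $\nabla\de_\mu\theta=O_\infty(1)$. Multiplication by $\de_\mu\theta$ is therefore bounded on $\cH^{-1}$, and the $\cH^{-2}$ norm of the last term is $\lesssim\rho+\eta E$.

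We sum \eqref{bd:q} over $\alpha$ and use \eqref{bd:p} for $\norm{Dp}$. The result is $P\lesssim\rho+\eta(P+E)$, and we absorb $\eta P$.
\end{proof}

We can now complete the proof of Lemma \ref{lem:decay}.

\begin{proof}[Proof of \eqref{bd:G1}]
Since $P\lesssim E$, \eqref{bd:p} gives $\norm{Dp}_{N-2}\lesssim E/t$. Then \eqref{bd:mixa} and \eqref{bd:A} yield $\norm{\de_1p}_{N-2}\lesssim E/t^2$. By \eqref{bd:prod} with $(Dp,Dg,N-2)$, also $\norm{\{p,g\}}_{N-2}\lesssim E/t^2$. We conclude because $G^1=-\de_1p-\{p,g\}$.
\end{proof}

\subsection{Bounds for the top-order energy}
\begin{proof}[Proof of \eqref{bd:energy}]
Let $|\alpha|=N$ and $\beta=\alpha+e_0$. We use \eqref{bd:fine} together with $\norm{\cD^\alpha p}\lesssim P$ and $\norm{\cD^\beta\xi}\lesssim E$ to get
\begin{equation}\label{bd:pair}
|\ip{\cD^\alpha\Box\xi,\cD^\beta\xi}|\lesssim|\ip{\cD^\alpha p,\dv\cD^\beta\xi}|+\frac{E(P+\eta E)}t\lesssim\frac{EP+\eta E^2}{t}.
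\end{equation}
By \eqref{def:D}, the scalar product on the left is $\frac12\frac{\dd}{\dd t}\norm{\de\de^\alpha\xi}^2$ plus a linear combination of integrals
\[
I=\int b\;\de^\gamma\xi\cdot\de^{\gamma'}\xi\,\dd a,\qquad|\gamma|=N+2,\quad|\gamma'|=N+1,\quad\gamma_0\leq2,\quad\gamma'_0\leq1 .
\]
Here $b$ is a component of $\de g$, or a product of two such components. From \eqref{bd:glow}, \eqref{bd:A} and $\de_0^2\xi=(\de_1^2+\de_2^2)\xi+G$ we know that
\begin{equation}\label{bd:b}
b,\de b=O_\infty(\eta/t),\qquad\norm{\de_0^2\xi}_{N-1}\lesssim E .
\end{equation}

We integrate by parts in $I$, in space and in time. Alternately, we move one derivative of $\gamma$ from the first factor to the second, and one derivative of $\gamma'$ from the second factor to the first. After $2N+3$ steps the two multi-indices have been exchanged. The number of steps is odd, so the main term has become $-I$. Hence $2I$ is a signed sum of terms
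\[
\int\de b\;\de^\kappa\xi\cdot\de^{\kappa'}\xi\,\dd a\qquad\text{and}\qquad\frac{\dd}{\dd t}\int b\;\de^\kappa\xi\cdot\de^{\kappa'}\xi\,\dd a,\qquad|\kappa|=|\kappa'|=N+1 .
\]
We can ensure that $\kappa_0,\kappa_0'\leq2$. This is automatic if $\gamma_0+\gamma_0'\leq2$. If $(\gamma_0,\gamma'_0)=(2,1)$, we move the time derivatives first; then $(\kappa_0,\kappa_0')$ equals $(1,1)$ in the first three steps and $(1,2)$ afterwards. By \eqref{bd:b}, all the factors $\de^\kappa\xi$, $\de^{\kappa'}\xi$ are thus $O(E)$. Therefore there is $R_I(t)$ with
\[
|R_I|+\Big|I-\frac{\dd R_I}{\dd t}\Big|\lesssim\frac{\eta E^2}t .
\]
At the lowest order, Lemmas \ref{lem:decay} and \ref{lem:force} give
\[
\frac12\frac{\dd}{\dd t}\norm{\de\xi}^2=\ip{G^1,\de_0f}+\ip{G^2,\de_0g}\lesssim\frac{E^2}{t^2}\leq\frac{\eta E^2}t .
\]
Adding this to the sum of \eqref{bd:pair} over $\alpha$, we obtain \eqref{bd:energy}, where $R$ is the corresponding linear combination of the $R_I$.
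\end{proof}

\subsection{Bounds on the low physical frequencies}
\begin{proof}[Proof of \eqref{bd:mor}]
Let $\chi\in C_c^\infty(\RR)$ be real, even, and equal to $1$ on $[-1,1]$. Define
\[
m(\ell)=\int_0^\ell\Big(\chi^2\big(s/K\big)-\frac1K\chi^2\big(s/K^2\big)\Big)\dd s .
\]
The integrand is even and has integral zero, so $m$ is odd and compactly supported. With $(k,\ell)$ now dual to $(x,y)$, let $B$ and $\Lambda$ be the Fourier multipliers with symbols
\[
\mathbf 1_{\{0<|k|\leq K\}}\frac{m(\ell)}k\qquad\text{and}\qquad\mathbf 1_{\{0<|k|\leq K\}}\chi(\ell/K).
\]
Both are self-adjoint, preserve real functions and commute with $\nabla$. The operators $B$ and $\nabla B$ have norm at most $C_K$ on $L^2$.

\medskip
$\bullet$ \textit{The commutator.} Let $\theta_\mu=(\de_\mu\theta)(t,y)$, so that $\theta_1=0$. We claim that
\begin{equation}\label{bd:commB}
\norm{[\de_\mu,B]+\Lambda\theta_\mu\Lambda}_{L^2\to L^2}\leq C/K+C_K\eta .
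\end{equation}
In the physical variables, $\de_\mu$ is the sum of a vector field with constant coefficients, of $h_\mu\de_x$ with $h_\mu=(\de_\mu h)(t,y)$, and of $v_\mu\cdot\nabla$. The first one commutes with $B$. By \eqref{eq:v}, $v_\mu=O_\infty(\eta)$, and so
\[
\norm{[v_\mu\cdot\nabla,B]\phi}=\norm{v_\mu\cdot\nabla B\phi-B\dv(v_\mu\phi)}\leq C_K\eta\norm{\phi}.
\]
Let $\check m$ be the convolution kernel of $m(-i\de_y)$ and set $z=y-y'$. On each mode $0<|k|\leq K$, the operator $[h_\mu\de_x,B]$ has kernel
\[
i\big(h_\mu(t,y)-h_\mu(t,y')\big)\check m(z)=\theta_\mu(t,y)\,iz\,\check m(z)+r(y,y'),\qquad|r(y,y')|\lesssim z^2|\check m(z)| .
\]
The first term is the kernel of $-\theta_\mu m'(-i\de_y)$. The remainder defines an operator of norm $\lesssim\norm{z^2\check m}_{L^1}\lesssim1/K$, since
\[
m''(\ell)=K^{-1}(\chi^2)'(\ell/K)-K^{-3}(\chi^2)'(\ell/K^2).
\]
On these modes, $m'(-i\de_y)-\Lambda^2$ has norm $\lesssim1/K$. The same is true for $[\theta_\mu,\Lambda]$, because $\theta_\mu$ is Lipschitz in $y$ and independent of $x$. This proves \eqref{bd:commB}.

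\medskip
$\bullet$ \textit{The functional.} Fix $|\alpha|=N$ and let $\zeta_\mu=\de_\mu\de^\alpha\xi$. Then
\[
\de_0\zeta_0=\de_1\zeta_1+\de_2\zeta_2+\de^\alpha G,\qquad\de_0\zeta_j=\de_j\zeta_0 .
\]
For $M_\alpha=\frac12\sum_\mu\ip{B\zeta_\mu,\zeta_\mu}$, an integration by parts in $a$ gives
\[
\frac{\dd M_\alpha}{\dd t}=\frac12\sum_\mu\ip{[\de_0,B]\zeta_\mu,\zeta_\mu}-\sum_j\ip{[\de_j,B]\zeta_0,\zeta_j}+\ip{B\zeta_0,\de^\alpha G}.
\]
Since $B$ commutes with $\dv$, \eqref{bd:crude} and $P\lesssim E$ imply
\[
|\ip{B\zeta_0,\de^\alpha G}|\leq|\ip{B\dv\zeta_0,\de^\alpha p}|+C_K\eta E^2\leq C_K\eta E^2,
\]
after enlarging $C_K$. By \eqref{bd:commB}, up to an error of size $(C/K+C_K\eta)E^2$ the other terms are equal to
\[
-\int\Big(\frac{\theta_0}2\sum_\mu|\Lambda\zeta_\mu|^2-\theta_2\,\Lambda\zeta_0\cdot\Lambda\zeta_2\Big)\dd x\,\dd y\leq-\frac\sigma2\sum_\mu\norm{\Lambda\zeta_\mu}^2,
\]
where we used $\theta_0-|\theta_2|\geq\sigma$ from \eqref{bd:theta}. We have shown that
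\begin{equation}\label{bd:Malpha}
\frac\sigma2\sum_\mu\norm{\Lambda\zeta_\mu}^2+\frac{\dd M_\alpha}{\dd t}\leq\Big(\frac CK+C_K\eta\Big)E^2 .
\end{equation}

\medskip
$\bullet$ \textit{Conclusion.} We split $\de_\mu\de^\alpha g$ into its $x$-average, the frequencies with $0<|k|\leq K$ and $|\ell|\leq K$, and the rest. For the average, \eqref{bd:zero} and \eqref{bd:g} give $\norm{[\de_\mu\de^\alpha g]}_{\cH^{-1}}\lesssim\norm{\de g}_{N-1}\lesssim\eta E$. Hence
\[
\norm{\de_\mu\de^\alpha g}_{\cH^{-1}}\lesssim\eta E+\norm{\Lambda\zeta_\mu}+E/K .
\]
By Lemma \ref{lem:P}, there is $C_0=C_0(h,N)$ such that
\[
P^2\leq C_0\sum_{|\alpha|=N}\sum_\mu\norm{\Lambda\de_\mu\de^\alpha\xi}^2+C_0(K^{-2}+\eta^2)E^2 .
\]
In view of \eqref{bd:Malpha}, the functional $M=\frac{2C_0}\sigma\sum_{|\alpha|=N}M_\alpha$ satisfies \eqref{bd:mor}. This completes the proof of Lemma \ref{lem:energy}, and with it the proof of Theorem \ref{th:main}.
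\end{proof}

\end{document}
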